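# Stable Ricci-flat manifolds with Kaluza–Klein ends are products

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is a folklore question whether a linearly stable Ricci-flat metric must have reduced holonomy. We answer it for manifolds asymptotic to $\mathbb R^d\times F$, where $d\ge4$ and $F$ is any closed Ricci-flat manifold: a stable such manifold is the product itself. No symmetry, spin or topological assumption is made. This follows from a splitting theorem for stable Ricci-flat manifolds with four independent harmonic functions of bounded gradient and square-integrable Hessian. The number four is sharp. We also prove, without symmetry, that a Ricci-flat cyclic ALF four-manifold with a compatible spin structure is hyperkähler.

## 1. Introduction

All manifolds are connected. On a complete Ricci-flat manifold $(M^n,g)$, set
$$Lh=\nabla^*\nabla h-2\mathring Rh,\qquad Q(h)=\int_M\langle Lh,h\rangle .$$
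We call $g$ *stable* if $Q(h)\ge0$ for every compactly supported symmetric 2-tensor $h$. On a closed manifold this is equivalent to the usual condition on transverse traceless (TT) tensors.

Metrics with a parallel spinor are stable [DWW]. The converse question, whether Ricci-flat metrics of generic holonomy are unstable, is a well-known open problem. See [BO], [Oz], and Acharya's conjecture in the compact case [Ac]. The standard examples of generic holonomy include the Euclidean black holes, which are asymptotic to $\mathbb R^d\times S^1$.

### Previous results

Gross, Perry and Yaffe [GPY] found the negative mode of the Schwarzschild metric. Biquard and Ozuch [BO] proved that the Kerr, Taub-bolt and Chen–Teo metrics are unstable. To my knowledge, the strongest general results are those of Ozuch [Oz, Theorems 1.2 and 1.6]:

* An ALF Ricci-flat four-manifold **with a nonzero bounded Killing field** is stable if and only if it is locally hyperkähler.
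* A Ricci-flat manifold asymptotic to $\mathbb R^d\times S^1$, $d\ge4$, at a rate $\tau>(d-2)/2$, **with a Killing field asymptotic to the generator of the circle**, is unstable unless that field is parallel.

Ozuch also treats the Myers–Perry metrics and static four-metrics. In each case the destabilizing tensor is built from a Killing field.

### New results

Let $(F,g_F)$ be a closed Ricci-flat manifold. We say that $(M,g)$ is *asymptotic to* $\mathbb R^d\times F$ if the complement of a compact set is identified with $(\mathbb R^d\setminus\text{ball})\times F$, and
$$|g-g_0|+r\,|\nabla^{g_0}(g-g_0)|=O(r^{-\tau})\qquad\text{for some }\tau>\tfrac{d-2}2. \tag{1}$$
Here $g_0=dy_1^2+\dots+dy_d^2+g_F$ and $r=|y|$. This is the usual decay rate in the definition of mass [Da], and it is the rate assumed in [Oz].

**Theorem A.** *Let $(M,g)$ be complete, Ricci-flat and asymptotic to $\mathbb R^d\times F$, with $d\ge4$.*

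1. *$M$ is stable if and only if $M$ is isometric to $\mathbb R^d\times F$ and $F$ is stable.*
2. *Suppose that $F$ is stable, that $|(\nabla^{g_0})^2(g-g_0)|\to0$, and that $M$ is not isometric to $\mathbb R^d\times F$. Then there is a nonzero smooth TT tensor $h\in W^{1,2}$ with $Lh=-\mu^2h$ for some $\mu>0$.*

For $F=S^1$ this removes the Killing field from Ozuch's higher-dimensional theorem. It also covers tori, and fibres with no Killing fields at all, such as K3 surfaces and manifolds with holonomy $SU(m)$, $G_2$ or $\mathrm{Spin}(7)$.

In part 2, the tensor $e^{\mu s}h$ solves the linearized vacuum equations on the spacetime $-ds^2+g$. So every nontrivial Kaluza–Klein soliton of this form has an exponentially growing mode.

Theorem A follows from a statement that assumes no model at infinity. Let $\mathcal H(M)$ be the space of harmonic functions $x$ with $\nabla x\in L^\infty$ and $\nabla^2x\in L^2$, modulo constants.

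**Theorem B.** *Let $(M,g)$ be complete, Ricci-flat and stable. If $\dim\mathcal H(M)\ge4$, then every element of $\mathcal H(M)$ has zero Hessian. Hence $M$ splits off a Euclidean factor of dimension $\dim\mathcal H(M)$.*

The number four is sharp. The Taub–NUT metric is stable and irreducible, and its three Gibbons–Hawking coordinates lie in $\mathcal H$.

The last result concerns the borderline case $d=3$, $n=4$. Call $(M^4,g)$ *cyclic ALF* if the complement of a compact set is a principal circle bundle over $\mathbb R^3\setminus\text{ball}$, and (1) holds with $d=3$ and
$$g_0=\theta^2+dy_1^2+dy_2^2+dy_3^2 .$$
Here $\theta$ is a positive constant multiple of a connection form, with $|d\theta|=O(r^{-2})$. A spin structure on $M$ is *compatible* if the frame dual to $(\theta,dy_1,dy_2,dy_3)$, once orthonormalized, lifts to it. If the circle bundle has odd degree, every spin structure is compatible, because $H^1(\,\cdot\,;\mathbb Z_2)$ of the end vanishes.

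**Theorem C.** *A complete Ricci-flat cyclic ALF four-manifold with a compatible spin structure is hyperkähler for one of its orientations.*

In particular, [Oz, Question 1.1], which asks whether stable gravitational instantons are locally hyperkähler, has a positive answer in this class. Stability is not even needed. If the curvature is $O(r^{-3})$, Minerbe's classification [Mi2] then shows that $M$ is $\mathbb R^3\times S^1$ or multi-Taub–NUT.

Theorem C is the cyclic ALF analogue of Nakajima's theorem on spin ALE spaces [Na]. For toric ALF metrics, Li and Sun proved that spin implies hyperkähler [LS, Proposition A.21]. Theorem C assumes no symmetry. Unlike the rigidity cases of the positive mass theorems [Da, Mi1], it also assumes nothing about the mass. The spin hypothesis cannot be dropped: Taub-bolt is not spin, and the spin structure of Schwarzschild is not compatible.

The folklore question is not settled here for closed manifolds, for ALE spaces, or for $d=3$ outside the setting of Theorem C.

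### The idea

Wang and Wang [WW] destabilize Einstein metrics on Riemannian submersions $\pi:M\to(B,\check g)$ by rescaling the base against the fibre. Their test tensor is $\pi^*\check g$, corrected by a multiple of $g$.

Our manifolds need not fibre over anything, since $F$ may collapse in the interior. We replace $\pi$ by a harmonic map $x:M\to\mathbb R^d$, which may have critical points, and test with
$$k=\tfrac12\nabla^2|x|^2-x^*g_{\mathbb R^d}.$$
The Hessian is a gauge term that makes the tensor decay, as in [Oz]. For $d\ge4$, the gauge-corrected second variation in this direction is minus a sum of squares; see (9). The dependence on $d$ is reminiscent of Derrick's scaling argument. The use of $\int|\nabla^2x|^2$ as a mass goes back, in the ALF setting, to Minerbe [Mi1].

## 2. Preliminaries

We write $\Delta=\operatorname{tr}\nabla^2$ and $(\operatorname{div}h)_b=\nabla^ah_{ab}$, and we identify vectors with 1-forms. On a Ricci-flat manifold one has the standard identities
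$$\Delta\nabla u=\operatorname{div}\nabla^2u=\nabla\Delta u,\qquad L\nabla^2u=-\nabla^2\Delta u, \tag{2}$$
$$\operatorname{tr}Lh=-\Delta\operatorname{tr}h,\qquad \operatorname{div}Lh=-\Delta\operatorname{div}h. \tag{3}$$

From now on $M$ is complete, noncompact and Ricci-flat. Fix a base point. Let $\chi=\chi_R$ be a smooth cutoff with $0\le\chi\le1$, equal to $1$ on $B_R$, supported in $B_{2R}$, and with $|\nabla\chi|\le C/R$.

If an $L^2$ tensor or spinor $v$ satisfies $\Delta v=cv$ with a constant $c\ge0$, then
$$\int|\nabla(\chi v)|^2+c\int\chi^2|v|^2=\int|\nabla\chi|^2|v|^2\to0 .$$
So $v$ is parallel, and it vanishes because $M$ has infinite volume. We call this the *$L^2$ Liouville property*.

**Lemma 1.** *Let $\mathcal U$ be the linear span of the smooth bounded subharmonic functions $u$ with $\Delta u\in L^1$. There is a linear functional $u\mapsto u_\infty$ on $\mathcal U$, equal to $\sup u$ when $u$ is subharmonic, with the following properties. For $u\in\mathcal U$, the gradient $\nabla u$ lies in the $L^2$ closure of $\nabla C_c^\infty(M)$. For $u,v\in\mathcal U$,*
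$$\int\langle\nabla u,\nabla v\rangle=\int(u_\infty-u)\,\Delta v. \tag{4}$$

*Proof.* Exhaust $M$ by smooth bounded domains $\Omega_m$. Let $u_m$ be harmonic in $\Omega_m$ and equal to $u$ on $\partial\Omega_m$.

If $u$ is subharmonic, then $u\le u_m\le u_{m+1}\le\sup u$ on $\Omega_m$. The limit is a bounded harmonic function, hence constant [CY], and the constant must be $\sup u$. By linearity, for every $u\in\mathcal U$ the $u_m$ converge boundedly to a constant $u_\infty$, which depends linearly on $u$.

Extend $w_m=u_m-u$ by zero. It is Lipschitz with compact support, and
$$\int|\nabla w_m|^2=\int w_m\Delta u\le C.$$
Hence $\nabla w_m\rightharpoonup-\nabla u$ weakly in $L^2$. Closed subspaces are weakly closed, so $\nabla u$ lies in the closure of $\nabla C_c^\infty$. Passing to the limit in $\int\langle\nabla w_m,\nabla v\rangle=-\int w_m\Delta v$ gives (4). ∎

**Lemma 2.** *If $M$ is stable, then for every compactly supported $h$ and every $f\in C_c^\infty(M)$,*
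$$Q(h)\ge2\int\langle\operatorname{div}h,\nabla f\rangle-\int|\nabla f|^2 .$$

*Proof.* For $u\in C_c^\infty$, (2) gives
$$0\le Q(h-\nabla^2u)=Q(h)-2\int\langle\operatorname{div}h,\nabla\Delta u\rangle+\int|\nabla\Delta u|^2 .$$
It therefore suffices to approximate $\nabla f$ in $L^2$ by fields $\nabla\Delta u$ with $u\in C_c^\infty$.

Put $u_\epsilon=(\Delta-\epsilon)^{-1}f$ for $\epsilon>0$. It lies in the domain of $\Delta^2$, and $\Delta u_\epsilon-f=\epsilon u_\epsilon$. By the spectral theorem,
$$\|\nabla\Delta u_\epsilon-\nabla f\|_2^2\le\sup_{\lambda\ge0}\frac{\lambda\epsilon^2}{(\lambda+\epsilon)^2}\,\|f\|_2^2=\frac\epsilon4\|f\|_2^2 .$$
On a complete manifold, $\Delta^2$ is essentially self-adjoint on $C_c^\infty$ [Ch]. So $u_\epsilon$ is a limit of $C_c^\infty$ functions in the graph norm of $\Delta^2$. That norm controls $\|\nabla\Delta u\|_2$. ∎

## 3. The second variation and the proof of Theorem B

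Let $x_1,\dots,x_d$ be harmonic functions with bounded gradients and $L^2$ Hessians. The indices $i,j$ run from $1$ to $d$, and repeated indices are summed. Define
$$X_i=\nabla x_i,\qquad H_i=\nabla^2x_i,\qquad G_{ij}=\langle X_i,X_j\rangle,\qquad N_{ij}=\langle H_i,H_j\rangle,$$
and put $\sigma=G_{ii}$ and $N=N_{ii}$. We also use the vector fields
$$T_{ij}=\nabla_{X_i}X_j=H_jX_i,\qquad S_{ij}=\tfrac12(T_{ij}+T_{ji}),\qquad t=T_{ii},$$
and write $|S|^2=\langle S_{ij},S_{ij}\rangle$. By (2),
$$\Delta X_i=0,\qquad \operatorname{tr}H_i=0,\qquad\operatorname{div}H_i=0,\qquad LH_i=0,$$
$$\nabla G_{ij}=2S_{ij},\qquad\nabla\sigma=2t,\qquad\Delta G_{ij}=2N_{ij}.$$

The pulled-back metric is $P=dx_i\otimes dx_i$, and the test tensor is
$$k=\tfrac12\nabla^2|x|^2-P=x_iH_i .$$
It satisfies $\operatorname{div}k=t$.

**Proposition 3.** *The limit $Q_\infty=\lim_{R\to\infty}Q(\chi_Rk)$ exists, and*
$$Q_\infty=\int\Big(2G_{ij}N_{ij}-\sigma N+4|S|^2-4\langle T_{ij},T_{ji}\rangle\Big). \tag{5}$$

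*Proof.* Put $\eta=\chi^2$ and $u_j=\eta x_j$. Then
$$\eta k=u_jH_j,\qquad \nabla u_j=\eta X_j+x_j\nabla\eta .$$
We write $\simeq$ for equality up to an error bounded by $C\int_{M\setminus B_R}N$, which tends to zero. The functions $|X_i|$ and $|x||\nabla\chi|$ are bounded independently of $R\ge1$. Hence a term that is quadratic in the $H_i$ and contains the factor $x_j\nabla\eta$ is such an error. All integrations by parts below involve compact supports.

Since $\Delta(|x|^2/2)=\sigma$, we have $Lk=-\nabla^2\sigma-LP$. Thus
$$Q(\chi k)=\int\eta\langle Lk,k\rangle+\int|\nabla\chi|^2|k|^2\simeq-\int\langle\nabla^2\sigma,\eta k\rangle-\int\langle P,L(u_jH_j)\rangle .$$
The first term on the right is
$$\int\langle\nabla\sigma,\ \eta t+k\nabla\eta\rangle\simeq2\int\eta|t|^2 .$$

For the second term, use
$$-L(u_jH_j)=(\Delta u_j)H_j+2\nabla_{\nabla u_j}H_j .$$
With $s_j=\langle P,H_j\rangle=H_j(X_i,X_i)$, the second term becomes
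$$\int\Big(s_j\Delta u_j+2\langle\nabla u_j,\nabla s_j\rangle-2\langle\nabla_{\nabla u_j}P,H_j\rangle\Big)=-\int s_j\Delta u_j-2\int\langle\nabla_{\nabla u_j}P,H_j\rangle .$$
Moreover $\langle\nabla_{X_j}P,H_j\rangle=2H_j(T_{ji},X_i)=2\langle T_{ji},T_{ij}\rangle$. Therefore
$$Q(\chi k)\simeq\int\eta\Big(2|t|^2-4\langle T_{ij},T_{ji}\rangle\Big)-\int s_j\Delta u_j. \tag{6}$$

The last integrand is supported on the annulus, but it is only linear in the Hessians and cannot be discarded. To evaluate it, put $E_{ij}=G_{ij}-\frac12\sigma\delta_{ij}$. Then
$$\operatorname{div}(E_{ij}X_i)=H_i(X_i,X_j)+H_j(X_i,X_i)-\langle t,X_j\rangle=s_j .$$
For any function $u$, (2) gives $X_i(\Delta u)=\Delta(X_iu)-2\langle H_i,\nabla^2u\rangle$. Using also $\operatorname{div}H_i=0$, we obtain
$$-\int s_j\Delta u_j=\int E_{ij}\,X_i(\Delta u_j)=\int(\Delta E_{ij})\langle X_i,\nabla u_j\rangle+2\int H_i(\nabla E_{ij},\nabla u_j).$$

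Now $\Delta E_{ij}=2N_{ij}-N\delta_{ij}$ and $\nabla E_{ij}=2S_{ij}-t\,\delta_{ij}$. Both integrands are thus quadratic in the Hessians, and we may replace $\nabla u_j$ by $\eta X_j$. This gives
$$-\int s_j\Delta u_j\simeq\int\eta\Big(2G_{ij}N_{ij}-\sigma N+4|S|^2-2|t|^2\Big).$$
Insert this in (6) and let $R\to\infty$. ∎

### Normalization

Assume now that the $x_i$ are linearly independent modulo constants. For $a\in\mathbb R^d\setminus\{0\}$, the function $a_ia_jG_{ij}=|\nabla(a_ix_i)|^2$ is bounded and subharmonic. It has integrable Laplacian and positive supremum. By polarization $G_{ij}\in\mathcal U$, and by Lemma 1 the matrix $(G_{ij})_\infty$ is positive definite.

After a linear change of the $x_i$, we may assume $(G_{ij})_\infty=\delta_{ij}$. Apply (4) to $u=v=G_{ij}$, summing over $i,j$, and then to $u=v=\sigma$. This yields
$$\int N=\int\big(G_{ij}N_{ij}+2|S|^2\big),\qquad\int\sigma N=d\int N-2\int|t|^2. \tag{7}$$

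### A sum of squares

Define 3-tensors on $M$ by
$$Y=dx_i\otimes H_i,\qquad \widehat Y_{abc}=Y_{abc}+Y_{bca}+Y_{cab},$$
where $a,b,c$ refer to an orthonormal frame. We have $|Y|^2=G_{ij}N_{ij}$ and
$$Y_{abc}Y_{bca}=\langle H_iX_j,H_jX_i\rangle=\langle T_{ji},T_{ij}\rangle .$$
Since the $H_i$ are symmetric and traceless, it follows that
$$\tfrac23|\widehat Y|^2=2|Y|^2+4\langle T_{ij},T_{ji}\rangle,\qquad \widehat Y_{aac}=2t_c. \tag{8}$$

Substituting (7) into (5) gives
$$Q_\infty=\int\Big((2-d)|Y|^2+(4-2d)|S|^2+2|t|^2-4\langle T_{ij},T_{ji}\rangle\Big).$$
Let $S^\circ_{ij}=S_{ij}-\frac1d\,t\,\delta_{ij}$, so that $d|S^\circ|^2=d|S|^2-|t|^2$. By (8), we reach the main identity:
$$\boxed{\,Q_\infty-\int|t|^2=-\int\Big(\tfrac23|\widehat Y|^2+d\,|S^\circ|^2+(d-4)\big(|Y|^2+|S|^2\big)\Big).} \tag{9}$$
Stability has not been used so far.

### Proof of Theorem B

Take any subspace of $\mathcal H(M)$ of finite dimension $d\ge4$, with a basis normalized as above. We have
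$$\operatorname{div}(\chi_Rk)=\chi_Rt+k\nabla\chi_R\longrightarrow t\quad\text{in }L^2 .$$
By Lemma 2, for all $f\in C_c^\infty$,
$$Q_\infty\ge2\int\langle t,\nabla f\rangle-\int|\nabla f|^2 .$$
By Lemma 1, $t=\frac12\nabla\sigma$ is an $L^2$ limit of such gradients. Hence $Q_\infty\ge\int|t|^2$.

Since $d\ge4$, identity (9) forces $\widehat Y=0$. Then $t=0$ by (8), so $\sigma$ is constant and $2N=\Delta\sigma=0$. Thus every $H_i$ vanishes.

Every element of $\mathcal H(M)$ lies in such a subspace, so all of them have parallel gradient. Independent functions with parallel gradients on a complete manifold split off a Euclidean factor. ∎

## 4. Proof of Theorem A

### Harmonic coordinates on the base

Decreasing $\tau$ if necessary, assume $\frac{d-2}2<\tau<d-1$. Since $d\ge4$, we have $\tau>1$. Extend the coordinates $y_i$ smoothly over $M$. By (1),
$$|\nabla^2y_i|=O(r^{-1-\tau}),\qquad \Delta r^{1-\tau}=-(\tau-1)(d-1-\tau)\,r^{-1-\tau}\,(1+o(1)).$$
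In particular $\nabla^2y_i\in L^2$.

For large $R_0$, let $\varphi=\min(r^{1-\tau},R_0^{1-\tau})$, extended by a constant over the compact part. This is a positive nonconstant superharmonic function. So $M$ has a minimal positive Green's operator $\mathcal G$ for $-\Delta$.

Comparison with $\varphi$ on an exhaustion gives $\mathcal G(r^{-1-\tau}1_{r>R_0})\le C\varphi$. The same bound holds for the potential of a bounded compactly supported function, by the maximum principle outside a compact set. Therefore $w_i=\mathcal G(\Delta y_i)$ is well defined, and
$$w_i=O(r^{1-\tau}),\qquad \Delta w_i=-\Delta y_i .$$

The functions $x_i=y_i+w_i$ are harmonic and independent modulo constants. They grow linearly, so their gradients are bounded by the Cheng–Yau estimate [CY].

The Bochner formula with a cutoff, followed by Caccioppoli's inequality, gives
$$\int_{R<r<2R}|\nabla^2w_i|^2\le C\int_{R/2<r<4R}\big(|\Delta w_i|^2+R^{-4}w_i^2\big)=O(R^{d-2-2\tau}).$$
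This is summable over dyadic $R$. Hence $\nabla^2x_i\in L^2$, and $\dim\mathcal H(M)\ge d$.

### Part 1

If $M$ is stable, Theorem B shows that it splits off $\mathbb R^d$. Translating a point $o$ in this factor gives points $o_m\to\infty$ with $(M,o_m)$ isometric to $(M,o)$. By (1), a subsequence of $(M,o_m)$ converges to $\mathbb R^d\times F$ in the pointed Gromov–Hausdorff sense. So $M$ is isometric to $\mathbb R^d\times F$.

On the product, a symmetric 2-tensor decomposes into families of functions, 1-forms and symmetric 2-tensors on $F$. The operator $L$ acts as $-\Delta_{\mathbb R^d}-\Delta_F$ on the first two types, and as $-\Delta_{\mathbb R^d}+L_F$ on the third. The spectrum of $-\Delta_{\mathbb R^d}$ is $[0,\infty)$. Thus the product is stable exactly when $F$ is.

### Part 2

The curvature is bounded, so $L$ is self-adjoint and bounded below, with form domain $W^{1,2}$. Let $h$ be supported in $\{r>R\}$. Stability of $g_0$ and the $C^2$ convergence of $g$ to $g_0$ give
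$$Q(h)\ge-o(1)\|h\|_{W^{1,2}}^2\qquad(R\to\infty).$$
Since $\|\nabla h\|_2^2\le Q(h)+C\|h\|_2^2$, this implies $Q(h)\ge-o(1)\|h\|_2^2$. The essential spectrum does not depend on compact subsets, so it lies in $[0,\infty)$.

By part 1, the bottom of the spectrum is negative. It is therefore an eigenvalue $-\mu^2$, with a smooth eigentensor $h\in W^{1,2}$. By (3), $\operatorname{tr}h$ and $\operatorname{div}h$ are $L^2$ solutions of $\Delta v=\mu^2v$. They vanish by the $L^2$ Liouville property. ∎

## 5. Proof of Theorem C

We compute the mass in two ways: from harmonic spinors, following Witten [Wi], and from a vector field asymptotic to the circle. Rescaling the base against the fibre shows that the two values agree. This step is a symmetry-free version of the equality of the ADM and Komar masses [Be].

We may assume $\frac12<\tau\le1$. In this section $a,b,c\in\{0,1,2,3\}$. Orthonormalizing the frame dual to $(\theta,dy_1,dy_2,dy_3)$ gives a $g$-orthonormal frame $e_0,\dots,e_3$ on the end, with
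$$\nabla e_a=O(r^{-1-\tau}),\qquad e_a(y_i)=\delta_{ai}+O(r^{-\tau}). \tag{10}$$
Extend the $e_a$ to smooth vector fields on $M$.

Let $\rho=1+\operatorname{dist}(o,\cdot)$. Let $\mathcal D$ be the space of tensors or spinors $v$ with $\nabla v\in L^2$ and $v/\rho\in L^2$. For $v\in\mathcal D$ we have $\nabla(\chi_Rv)\to\nabla v$ in $L^2$.

For compactly supported $v$, Hardy's inequality $\|v/\rho\|_2\le C\|\nabla v\|_2$ holds. It follows by applying to $|v|$ the radial Hardy inequality on the end and the Poincaré inequality on a compact set.

### Step 1. Two harmonic spinors

Let $\mathrm{Spin}(4)=\mathrm{Sp}(1)\times\mathrm{Sp}(1)$ act on the half-spin spaces $\mathbb H$ by $\psi^\pm\mapsto u_\pm\psi^\pm$, and on $\mathbb R^4=\mathbb H$ by $v\mapsto u_+v\bar u_-$. Write $(\varepsilon_0,\dots,\varepsilon_3)=(1,\mathbf i,\mathbf j,\mathbf k)$. In a local spin frame, the Dirac operator is
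$$D\psi^+=-\sum_b\bar\varepsilon_b\nabla_b\psi^+,\qquad D\psi^-=\sum_b\varepsilon_b\nabla_b\psi^- .$$

By compatibility, there are smooth spinors $\psi_0^\pm$ that equal $1\in\mathbb H$ near infinity in a lift of the frame $(e_a)$. By (10), $\nabla\psi_0^\pm\in L^2$.

On an exhaustion, solve $\Delta\psi=0$ with boundary values $\psi_0^\pm$. The solutions have norm at most $1$, by the maximum principle. Their energy is at most $\|\nabla\psi_0^\pm\|_2^2$. By Hardy's inequality and elliptic regularity, a subsequence converges to spinors $\psi^\pm$ with
$$\Delta\psi^\pm=0,\qquad|\psi^\pm|\le1,\qquad\psi^\pm-\psi_0^\pm\in\mathcal D .$$
The Lichnerowicz formula $D^2=-\Delta$ gives $\Delta D\psi^\pm=0$. Hence $D\psi^\pm=0$, by the $L^2$ Liouville property.

Put
$$p=|\psi^+|^2,\qquad q=|\psi^-|^2,\qquad m=\int\big(|\nabla\psi^+|^2+|\nabla\psi^-|^2\big).$$
Then $\Delta p=2|\nabla\psi^+|^2$ and $\Delta q=2|\nabla\psi^-|^2$. Since $1/\rho\notin L^2$, we have $\sup p=\sup q=1$. Lemma 1 gives
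$$\int\langle\nabla p,\nabla q\rangle=\int(1-p)\Delta q=\int(1-q)\Delta p,$$
and therefore
$$\int\Delta(pq)=\int(\Delta p+\Delta q)=2m. \tag{11}$$

### Step 2. A conformal frame

The formula $\xi_a=\psi^+\varepsilon_a\overline{\psi^-}$ defines four global vector fields. They satisfy $\langle\xi_a,\xi_b\rangle=pq\,\delta_{ab}$ and $\xi_a-e_a\in\mathcal D$.

Fix $a$, and write $\nabla\xi_a=Z^++Z^-$, where
$$Z_b^+=(\nabla_b\psi^+)\,\varepsilon_a\,\overline{\psi^-},\qquad Z_b^-=\psi^+\varepsilon_a\,\overline{\nabla_b\psi^-}.$$
Then $|Z^+|^2=q|\nabla\psi^+|^2$ and $|Z^-|^2=p|\nabla\psi^-|^2$. The Dirac equations give
$$\sum_b\bar\varepsilon_bZ_b^+=0,\qquad\sum_bZ_b^-\bar\varepsilon_b=0 .$$

Write $Z_b^\pm=\sum_cZ^\pm_{bc}\varepsilon_c$. The real parts of these two equations say $\operatorname{tr}Z^\pm=0$. The imaginary parts say
$$Z^\pm_{01}-Z^\pm_{10}=\pm(Z^\pm_{23}-Z^\pm_{32}),$$
together with the cyclic permutations of $1,2,3$.

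So $\operatorname{div}\xi_a=0$. Also, the skew part of $Z^+$ is self-dual and that of $Z^-$ is anti-self-dual, so they are orthogonal. Since $\operatorname{tr}(Z\circ Z)=|Z_{\rm sym}|^2-|Z_{\rm skew}|^2$ for any 2-tensor $Z$, we obtain
$$\operatorname{tr}(\nabla\xi_0\circ\nabla\xi_0)\ge-q|\nabla\psi^+|^2-p|\nabla\psi^-|^2. \tag{12}$$

### Step 3. Four boundary invariants

For vector fields $V,W$ with $L^2$ covariant derivatives, define the symmetric form
$$K(V,W)=\int\big(\operatorname{tr}(\nabla V\circ\nabla W)-\operatorname{div}V\operatorname{div}W\big).$$
If $V$ has compact support, then $K(V,W)=-\int\operatorname{Ric}(V,W)=0$. By approximation, $K(V,W)=0$ for all $V\in\mathcal D$. Hence, for each $a$,
$$K_a:=K(e_a,e_a)=K(\xi_a,\xi_a)=\int\operatorname{tr}(\nabla\xi_a\circ\nabla\xi_a).$$

Take the divergence of $\sum_a\xi_a\otimes\xi_a=pq\,g$ twice. Using $\operatorname{div}\xi_a=0$ and $\operatorname{Ric}=0$, we get $\sum_a\operatorname{tr}(\nabla\xi_a\circ\nabla\xi_a)=\Delta(pq)$. By (11),
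$$K_0+K_1+K_2+K_3=2m. \tag{13}$$

### Step 4. Rescaling the base

We claim that
$$3K_0+K_1+K_2+K_3=0. \tag{14}$$

Let $\zeta\in C_c^\infty(\mathbb R^3)$ equal $1$ for $|y|\le1$ and vanish for $|y|\ge2$. Put $f(y)=\frac12\zeta(y/R)|y|^2$. With the convention $\partial_0=0$, define
$$\phi_{ab}=\partial_a\partial_bf-\tfrac12(\Delta_{\mathbb R^3}f)\,\delta_{ab}.$$
For $r\le R$ this is the constant matrix $-\frac12\operatorname{diag}(3,1,1,1)$. So the $\phi_{ab}$ extend to compactly supported functions on $M$, bounded uniformly in $R$.

On the end, put $\Gamma_{bac}=\langle\nabla_{e_b}e_a,e_c\rangle$. Summing over repeated indices,
$$
\begin{aligned}
0=K(\phi_{ab}e_b,e_a)={}&\int\phi_{ab}\big(\operatorname{tr}(\nabla e_b\circ\nabla e_a)-\operatorname{div}e_b\operatorname{div}e_a\big)\\
&+\int_{R<r<2R}\big(\Gamma_{bac}\,e_c(\phi_{ab})-e_b(\phi_{ab})\operatorname{div}e_a\big).
\end{aligned}
$$
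By dominated convergence, the first integral tends to $-\frac12(3K_0+K_1+K_2+K_3)$.

In the second integral, replace each derivative $e_c(\phi_{ab})$ by $\partial_c\phi_{ab}$. By (10), the total error is $O(R^3\cdot R^{-1-\tau}\cdot R^{-1-\tau})$, which tends to zero.

The resulting integrand vanishes identically. Indeed, $\Gamma_{bac}$ is skew in $a,c$, and $\Gamma_{aac}=-\operatorname{div}e_c$. Hence
$$\Gamma_{bac}\,\partial_c\phi_{ab}=\tfrac12(\operatorname{div}e_c)\,\partial_c\Delta_{\mathbb R^3}f=(\partial_b\phi_{ab})\operatorname{div}e_a .$$
This proves (14).

### Step 5. Conclusion

Subtracting (13) from (14) gives $K_0=-m$. Integrating (12) then yields
$$\int\Big((1-q)|\nabla\psi^+|^2+(1-p)|\nabla\psi^-|^2\Big)\le0 .$$
Both terms are nonnegative, so both vanish.

If $q\equiv1$, then $2|\nabla\psi^-|^2=\Delta q=0$. Otherwise $q<1$ everywhere, by the strong maximum principle, and so $\nabla\psi^+=0$. In either case there is a nonzero parallel half-spinor. The holonomy therefore lies in one of the two subgroups $\mathrm{Sp}(1)\subset SO(4)$, and $M$ is hyperkähler. ∎

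## References

[Ac] B. S. Acharya, *Supersymmetry, Ricci flat manifolds and the string landscape*, JHEP 08 (2020), 128.

[Be] R. Beig, *Arnowitt–Deser–Misner energy and $g_{00}$*, Phys. Lett. A 69 (1978), 153–155.

[BO] O. Biquard and T. Ozuch, *Instability of conformally Kähler, Einstein metrics*, arXiv:2310.10109.

[Ch] P. R. Chernoff, *Essential self-adjointness of powers of generators of hyperbolic equations*, J. Funct. Anal. 12 (1973), 401–414.

[CY] S.-Y. Cheng and S.-T. Yau, *Differential equations on Riemannian manifolds and their geometric applications*, Comm. Pure Appl. Math. 28 (1975), 333–354.

[Da] X. Dai, *A positive mass theorem for spaces with asymptotic SUSY compactification*, Comm. Math. Phys. 244 (2004), 335–345.

[DWW] X. Dai, X. Wang and G. Wei, *On the stability of Riemannian manifold with parallel spinors*, Invent. Math. 161 (2005), 151–176.

[GPY] D. J. Gross, M. J. Perry and L. G. Yaffe, *Instability of flat space at finite temperature*, Phys. Rev. D 25 (1982), 330–355.

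[LS] M. Li and S. Sun, *Compact toric Einstein four-manifolds*, arXiv:2610.10425.

[Mi1] V. Minerbe, *A mass for ALF manifolds*, Comm. Math. Phys. 289 (2009), 925–955.

[Mi2] V. Minerbe, *Rigidity for multi-Taub-NUT metrics*, J. Reine Angew. Math. 656 (2011), 47–58.

[Na] H. Nakajima, *Self-duality of ALE Ricci-flat 4-manifolds and positive mass theorem*, Adv. Stud. Pure Math. 18-I (1990), 385–396.

[Oz] T. Ozuch, *Stability of gravitational instantons with a bounded Killing vector field*, arXiv:2608.31008.

[WW] C. Wang and Y. K. Wang, *Stability of Einstein metrics on fiber bundles*, arXiv preprint, August 2018.

[Wi] E. Witten, *A new proof of the positive energy theorem*, Comm. Math. Phys. 80 (1981), 381–402.
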